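# A Nullstellensatz for $\mathbb E_n$-quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that an $\mathbb E_{2q}$-ring with $p^q=0$ is acyclic for every Morava $K$-theory of finite height, and that $2q$ is optimal at every prime and every positive height. More generally, for any $\mathbb E_\infty$-ring $A$ we determine which ideals of $\pi_0A$ can be killed in an $\mathbb E_n$-$A$-algebra that is not $K(h)$-acyclic.

## 1. Introduction

Killing an element of a structured ring spectrum also kills its power operations, and this can destroy all chromatic information. By a theorem of Hopkins and Mahowald, the free $\mathbb E_2$-ring with $p=0$ is $\mathbb F_p$. By the solution of May's nilpotence conjecture [MNN15], an $\mathbb E_\infty$-ring in which any power of $p$ vanishes is $K(h)$-acyclic for all finite $h$. Hahn extended this to the higher $v_i$ [Hah16]. In the opposite direction, Burklund showed that for fixed $n$ a large enough power of an element can be killed at no further cost. For instance, $\mathbb S/p^{n+1}$ is an $\mathbb E_n$-ring when $p$ is odd [Bur22]. These results leave open exactly which elements an $\mathbb E_n$-ring can kill.

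For powers of $p$ the problem was posed by Hahn [Hah17, Question 4]. Let $f_p(q,h)$ be the least $n$ such that the free $\mathbb E_n$-ring with $p^q=0$ is $K(h)$-acyclic. Hahn proved $f_p(q,1)\le 2q$, and at odd primes he deduced $f_p(q,h)\ge 2q$ from the Cohen–Moore–Neisendorfer theorem. His calculations at height $2$ suggested that the free $\mathbb E_4$-ring with $4=0$ might not be $K(2)$-acyclic. We show that $f_p(q,h)=2q$ in all cases.

**Theorem 1.1.** *Let $p$ be any prime and let $n,q,h\ge1$. There is an $\mathbb E_n$-ring $R$ with $p^q=0$ and $K(h)_*R\ne0$ if and only if $n\le 2q-1$.*

This gives the optimal form of May's nilpotence theorem for $\mathbb E_n$-rings.

**Corollary 1.2.** *Let $R$ be an $\mathbb E_{2q}$-ring and let $x\in\pi_*R$ satisfy $p^qx=0$. If $x$ is nilpotent in $H_*(R;\mathbb F_p)$, then $x$ is nilpotent. This is false for $\mathbb E_{2q-1}$-rings.*

Theorem 1.1 is a special case of a formula which applies to all elements. Let $E=E(k)$ be the Lubin–Tate theory of the height $h$ Honda formal group over a perfect field $k$. Let $\mathcal O$ be the quotient of $E^0B\Sigma_p$ by the transfer ideal, and let $e\in\mathcal O$ be the Euler class of the reduced complex permutation representation. The total power operation is a ring map $\psi\colon E_0\to\mathcal O$, which makes $\mathcal O$ a finite free $E_0$-module. We write $\operatorname{Tr}\colon\mathcal O\to E_0$ for the trace of $\psi$, and put
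$$J_q=\operatorname{Tr}(e^q\mathcal O)\subseteq E_0 .$$

**Theorem 1.3.** *Let $n\ge1$. An ideal of $E_0$ maps to zero in some nonzero $K(h)$-local $\mathbb E_n$-$E$-algebra if and only if it is contained in $J_{\lfloor n/2\rfloor+1}$.*

Combined with the chromatic Nullstellensatz of Burklund, Schlank and Yuan [BSY22], this settles the problem over every base.

**Theorem 1.4.** *Let $A$ be an $\mathbb E_\infty$-ring, let $I\subseteq\pi_0A$ be an ideal, and let $n,h\ge1$. The following are equivalent.*

- *The ideal $I$ maps to zero in some $\mathbb E_n$-$A$-algebra $R$ with $K(h)_*R\neq0$.*
- *For some algebraically closed field $k$, there is an $\mathbb E_\infty$-map $A\to E(k)$ which carries $I$ into $J_{\lfloor n/2\rfloor+1}$.*

The ideal $J_q$ lies in a power of the maximal ideal which grows linearly with $q$. This yields a converse to Burklund's construction of $\mathbb E_n$-structures on generalized Moore spectra.

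**Corollary 1.5.** *Put $q=\lfloor n/2\rfloor+1$. If $R$ is an $\mathbb E_n$-ring and $v_j^a=0$ in $BP_*R$ for some $a\le\frac{p-1}{p}q$, then $K(h)_*R=0$ for $j\le h<\infty$. If $\mathbb S/(p^{i_0},v_1^{i_1},\dots,v_{h-1}^{i_{h-1}})$ is an $\mathbb E_n$-ring, then $i_0\ge q$ and $i_j>\frac{p-1}{p}q$ for all $j$.*

Whether $x\in E_0$ can be killed is governed by the character which $x$ defines on the Morava $K$-theory of a free $\mathbb E_{n+1}$-algebra. These rings are complicated (see [Yam88, Tam02, BHK19]), but we need only their characters. In Section 2 we arrange the groups of characters into a homology theory on graded commutative algebras, deferring the proof of exactness to Appendix A. In Section 3 we construct algebras which kill $J_q$. In Section 4 we show that over a finite field the relevant groups are finite, which is where Burklund's theorem enters. We then determine them by counting elements in two EHP-type sequences. The theorems are assembled in Section 5.

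At height $1$ we have $J_q=(p^q)$. At larger heights the ideals need not be generated by monomials.

**Example 1.6.** Take $p=h=2$ and $k=\overline{\mathbb F}_2$. By [Rez08] we have $E_0=W(k)[[a]]$, $\mathcal O=E_0[d]/(d^3-ad-2)$, $(e)=(d)$ and $\psi(a)=a^2+3d-ad^2$. Then $d^3-\psi(a)d^2+4=0$, and $1,\,2/d,\,4/d^2$ is a basis of $\mathcal O$ over $\psi$. It follows that
$$J_1=(2,a),\qquad J_2=(4,2a,a^2),\qquad J_3=(a^3-12,\ 2a^2,\ 4a).$$
So $a^3-12$ vanishes in a nonzero $K(2)$-local $\mathbb E_5$-algebra, although neither $a^3$ nor $12$ vanishes in a nonzero $K(2)$-local $\mathbb E_4$-algebra. ◁

The algebras in our theorems may have any number of cells. We do not determine the largest $n$ for which the two-cell complex $\mathbb S/p^q$ is itself an $\mathbb E_n$-ring.

### Conventions

1. We write $\mathbb G$ for the formal group over $E_0$, and $\mathfrak m=(u_0,\dots,u_{h-1})$ for the maximal ideal with its usual generators, where $u_0=p$. We fix an equivalence $\Sigma^2E\simeq E$ of $E$-modules.
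2. Outside Section 5, modules and algebras are formed in $K(h)$-local $E$-modules. The free $\mathbb E_n$-algebra and free commutative algebra functors are $\operatorname{Free}_n$ and $\operatorname{Sym}$. The total power operation is $P_w\colon E_0\to E^0B\Sigma_w$.
3. Graded objects are graded by a weight $w\ge0$, and $Y(w)$ denotes $Y$ placed in weight $w$. Duals are taken weight by weight.
4. For a module $M$, let $K_*M$ be the base change of $K(h)_*M$ along the flat map $K(h)_*E\to E_*/\mathfrak m$. We regard it as a $\mathbb Z/2$-graded $k$-vector space. This is a conservative homology theory with a Künneth isomorphism.
5. At odd primes $K_*$ is symmetric monoidal. At $p=2$ it carries an odd derivation $Q$ with $Q^2=0$, and the symmetry is $a\otimes b\mapsto b\otimes a+Qb\otimes Qa$ [Wür86]. So if $R$ is homotopy commutative, the elements $Qa\in K_*R$ are central and square to zero. At every prime, squares of homogeneous elements are central.
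6. A *character* of a $k$-algebra is a $k$-algebra map to $k$, with no condition on gradings. A character is *trivial* if it vanishes in positive weights.

## 2. A homology theory of characters

We begin by explaining how characters obstruct quotients.

**Recollection 2.1.** The modules $\operatorname{Sym}^w(E)$ are finite free and even, and $\mathbb T=\bigoplus_w\pi_0\operatorname{Sym}^w(E)$ is a polynomial ring over $E_0$ [Str98, Rez09]. We write $z$ for its generator of weight $1$. An element $x\in E_0$ determines an $\mathbb E_\infty$-map $\operatorname{ev}_x\colon\operatorname{Sym}(E)\to E$, and hence a character $\chi_x$ of $K_*\operatorname{Sym}(E)=\mathbb T/\mathfrak m$.

The cofreeness theorem ([BSY22, §3], see also [Rez26]) says that *every character of $\mathbb T/\mathfrak m$ is $\chi_x$ for a unique $x\in E_0$.* Addition in $E_0$ corresponds to convolution of characters. ◁

**Definition 2.2.** Let $\mathfrak a_q$ be the set of $x\in E_0$ for which $\chi_x$ is trivial on $K_*\operatorname{Free}_{2q-1}(E)$. ◁

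In weight $w$ this asks that $P_w(x)$ vanish in the Morava $K$-cohomology of the space of unordered configurations of $w$ points in $\mathbb R^{2q-1}$. Since $P_w$ is multiplicative, the subgroup $\mathfrak a_q$ is an ideal. These ideals decrease, $\mathfrak a_1=\mathfrak m$, and $\bigcap_q\mathfrak a_q=0$ by Recollection 2.1.

**Lemma 2.3.** *Let $q\ge2$. If $x$ maps to zero in a nonzero $\mathbb E_{2q-2}$-algebra, then $x\in\mathfrak a_q$.*

*Proof.* Put $F=\operatorname{Free}_{2q-1}(E)$. By the main theorem of [HL21], the free $\mathbb E_{2q-2}$-algebra with $x=0$ is $E\otimes_FE$, where the two maps $F\to E$ send the generator to $x$ and to $0$. If $x\notin\mathfrak a_q$, choose a homogeneous $a\in K_*F$ of positive weight with $\chi_x(a)\ne0$. The central element $a^2$ acts on $\operatorname{Tor}^{K_*F}(k,k)$ both invertibly and by zero. The Künneth spectral sequence therefore vanishes, and $E\otimes_FE=0$. ∎

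To compute $\mathfrak a_q$, we realize free $\mathbb E_i$-algebras as duals of iterated suspensions of commutative algebras.

**Construction 2.4.** Let $\mathcal A$ be the $\infty$-category of graded commutative algebras $A$ such that $A_0=E$ and every $A_w$ is perfect. It is pointed and has finite limits and colimits. The cofiber of $A\to B$ is $B\otimes_AE$, and $\Sigma A=E\otimes_AE$.

The object $\Sigma^iA$ is an $\mathbb E_i$-cogroup, so
$$F_iA=(\Sigma^iA)^\vee$$
is an $\mathbb E_i$-algebra in cocommutative coalgebras. For $i\ge2$, let $G_iA$ be the abelian group of characters of $K_*F_iA$ under convolution. This is a covariant functor of $A$, and $G_i\Sigma A=G_{i+1}A$. When $k$ is finite, restriction to bounded weights makes $G_iA$ a profinite group. ◁

**Lemma 2.5.** *Let $Y$ be a perfect module and let $i\geq 1$.*

1. *A cofiber sequence $A\to B\to C$ in $\mathcal A$ gives an equivalence $F_iA\simeq F_iB\otimes_{F_iC}E$.*
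2. *There is a natural equivalence of $\mathbb E_i$-algebras $F_i\operatorname{Sym}(Y(w))\simeq\operatorname{Sym}(\Sigma^{-i}Y^\vee(w))$.*
3. *There is a natural equivalence of $\mathbb E_i$-algebras $F_i(E\oplus Y(1))\simeq\operatorname{Free}_i(\Sigma^{-i}Y^\vee(1))$.*

*Proof.* The fiber of any map in $\mathcal A$ lies in positive weights. The Tot tower of its Amitsur complex therefore stabilizes, in each weight, to the source of the map. For $\Sigma^iA\to\Sigma^iB$ the Amitsur complex is the cobar complex $\Sigma^iB\otimes(\Sigma^iC)^{\otimes\bullet}$. Dualizing gives (1).

For (2), put $Z=\Sigma^iY(w)$. The cogroup structure on $\operatorname{Sym}(Z)$ comes from the diagonal of $Z$, so its dual is a commutative algebra. The resulting map $\operatorname{Sym}(Z^\vee)\to\operatorname{Sym}(Z)^\vee$ is the norm map in each weight. It is an equivalence by $K(h)$-local Tate vanishing [HSa96].

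Applying the first paragraph to the augmentations $\Sigma^jA\to E$ shows that the $i$-fold bar construction of $F_iA$ is $A^\vee$. Hence the map $\operatorname{Free}_i(\Sigma^{-i}Y^\vee(1))\to F_i(E\oplus Y(1))$ becomes an equivalence after $i$ bar constructions. The bar construction is conservative on connected graded algebras [Bur22, Appendix A], which proves (3). ∎

By (2), each $y\in\pi_0\Sigma^iY$ determines an $\mathbb E_\infty$-map $F_i\operatorname{Sym}(Y(w))\to E$. This defines a natural homomorphism
$$\pi_0\Sigma^iY\longrightarrow G_i\operatorname{Sym}(Y(w)).\tag{2.1}$$

**Construction 2.6.** Every $A\in\mathcal A$ has a functorial cell filtration. Set $\operatorname{sk}_0A=E$. Let $X_w$ be the fiber of $(\operatorname{sk}_{w-1}A)_w\to A_w$, and let $\operatorname{sk}_wA$ be the cofiber of $\operatorname{Sym}(X_w(w))\to\operatorname{sk}_{w-1}A$. Then $\operatorname{sk}_wA\to A$ is an equivalence through weight $w$, and there are cofiber sequences
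$$\operatorname{sk}_{w-1}A\to\operatorname{sk}_wA\to\operatorname{Sym}(L_wA(w)).$$
Here $L_wA=\Sigma X_w$ is the weight $w$ part of the derived indecomposables of $A$. We call $A$ *finite* if $L_wA=0$ for $w\gg0$. Finite algebras are closed under cofibers. ◁

**Proposition 2.7.** *Suppose that $k$ is finite. A cofiber sequence $A\to B\to C$ of finite algebras induces a long exact sequence*
$$G_2A\to G_2B\to G_2C\to G_3A\to G_3B\to\cdots .$$
*The map (2.1) is an isomorphism of profinite groups for every perfect $Y$ and every $i\ge2$.*

The proof is given in Appendix A.

## 3. Killing the trace ideals

In this section $k$ is any perfect field. We use the standard description of power operations by isogenies [Str98, AHS04, Rez09]. The quotient of $E^0B\Sigma_{p^r}$ by transfers classifies subgroups $A\subset\mathbb G$ of order $p^r$, and the total power operation classifies $\mathbb G/A$. Up to a unit, $e$ is the derivative of the universal isogeny of degree $p$.

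The subgroup $\mathbb G[p]$ defines a natural ring endomorphism $\Psi$ of $\pi_0$ of a commutative algebra, and $\Psi^r$ is the operation defined by $\mathbb G[p^r]$. Since $\mathbb G/\mathbb G[p]\cong\mathbb G$, it acts on $E_0$ by an automorphism.

**Lemma 3.1.** *The map $\psi$ is finite free of rank $(p^h-1)/(p-1)$. For $\kappa\in\mathcal O$ and $r\ge1$,*
$$\Psi^r(\operatorname{Tr}\kappa)=\sum_B\kappa\big(\mathbb G/B,\ \mathbb G[p^r]/B\big),\tag{3.1}$$
*where $B$ runs over the subgroups of index $p$ in $\mathbb G[p^r]$ over an algebraic closure of the fraction field of $E_0$. Moreover $pJ_q\subseteq J_{q+1}$, and*
$$J_q\subseteq\mathfrak m^{\lceil cq\rceil},\qquad\text{where } c=\frac{p^h-p^{h-1}}{p^h-1}>\frac{p-1}{p}.$$

*Proof.* Passage to the dual isogeny, $(\mathbb G,A)\mapsto(\mathbb G/A,\mathbb G[p]/A)$, identifies $\psi$ with the structure map of the scheme of index $p$ subgroups of $\mathbb G[p]$. That map is finite and generically étale of the stated degree. It is flat because $\mathcal O$ is Cohen–Macaulay and $E_0$ is regular. The right side of (3.1) is the sum of $\kappa$ over the fiber of $\psi$ above $\mathbb G/\mathbb G[p^r]$, which proves the formula.

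The derivatives of an isogeny and its dual multiply to $p$. So $e$ divides $p$, and $pJ_q\subseteq J_{q+1}$.

Let $\nu$ be the $\mathfrak m$-adic order valuation of $E_0$, extended to the algebraic closure. The Weierstrass polynomial of $[p](X)/X$ is Eisenstein for $\nu$, so each nonzero point of $\mathbb G[p]$ has valuation $1/(p^h-1)$. For $B\subset\mathbb G[p]$ of index $p$, the derivative of $\mathbb G\to\mathbb G/B$ thus has valuation $(p^{h-1}-1)/(p^h-1)$. Hence $e(\mathbb G/B,\mathbb G[p]/B)$ has valuation $c$. Now apply (3.1) with $r=1$. ∎

**Construction 3.2.** Put $D=\operatorname{Sym}^p(E)$, and let
$$\theta\colon\operatorname{Sym}(D(p))\to\operatorname{Sym}(E(1))$$
be the map which is the identity in weight $p$. For $y\in\pi_0\Sigma^{2q}D$, let $f_y$ be the composite $\mathbb E_{2q}$-map
$$\operatorname{Sym}(E)\simeq F_{2q}\operatorname{Sym}(E(1))\xrightarrow{F_{2q}\theta}F_{2q}\operatorname{Sym}(D(p))\xrightarrow{\ y\ }E .$$
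It sends $z$ to zero for reasons of weight. By Recollection 2.1 there is a unique $V_q(y)\in E_0$ with $K_*f_y=\chi_{V_q(y)}$. Thus $V_q$ is the map induced by $\theta$ on $G_{2q}$. ◁

**Proposition 3.3.** *The image of $V_q$ is $J_q$.*

*Proof.* The algebra map $\Sigma^{2q}\theta$ extends the assembly map $\Sigma^{2q}\operatorname{Sym}^p(E)\to\operatorname{Sym}^p(\Sigma^{2q}E)$. The latter is induced by the zero section of $q$ copies of the reduced complex permutation representation. Under the norm and Thom isomorphisms, it is multiplication by $e^q$ on $E^0B\Sigma_p$. Let $\kappa\in e^qE^0B\Sigma_p$ be the image of $y$. We will show that $V_q(y)=\operatorname{Tr}\kappa$.

The norm carries the structure map $\operatorname{Sym}^s\operatorname{Sym}^p\to\operatorname{Sym}^{ps}$ to a transfer. So in weight $ps$ the functional $f_y\colon\mathbb T\to E_0$ is given by the class
$$\operatorname{tr}_{\Sigma_p\wr\Sigma_s}^{\Sigma_{ps}}\big(\kappa^{\otimes s}\big)\in E^0B\Sigma_{ps},$$
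where $\kappa^{\otimes s}$ is the external total power operation.

The value $f_y(\Psi^rz)$ is obtained by taking $ps=p^{rh}$ and evaluating this class at the subgroup $\mathbb G[p^r]$. By the character formula for transfers [HKR00, Theorem D], the result is a sum over the translation-invariant partitions of the dual group of $\mathbb G[p^r]$ into blocks of size $p$. These correspond to the subgroups $B\subset\mathbb G[p^r]$ of index $p$. By the character formula for power operations [BS17], the term of $B$ is $\kappa(\mathbb G/B,\mathbb G[p^r]/B)$. So (3.1) gives
$$f_y(\Psi^rz)=\Psi^r(\operatorname{Tr}\kappa).$$

The ring $E^0B\Sigma_{p^h}$ is local, so evaluation at $\mathbb G[p]$ agrees modulo $\mathfrak m$ with restriction to a point. This says that $\Psi(a)\equiv a^{p^h}$ modulo $\mathfrak m\mathbb T$ for all $a\in\mathbb T$. Consequently, if two $E_0$-algebra maps $f,g\colon\mathbb T\to E_0$ agree modulo $\mathfrak m^j$ with $j\ge1$, then $\Psi^{-1}f\Psi$ and $\Psi^{-1}g\Psi$ agree modulo $\mathfrak m^{j+1}$.

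Apply this $r$ times to $f_y$ and $\operatorname{ev}_{V_q(y)}$, and evaluate at $z$. We find that $\operatorname{Tr}\kappa\equiv V_q(y)$ modulo $\mathfrak m^{r+1}$ for every $r$. ∎

**Corollary 3.4.** *The ideal $J_q$ maps to zero in a nonzero $\mathbb E_{2q-1}$-algebra.*

*Proof.* Given $x=V_q(y)$, form $R=E\otimes_{\operatorname{Sym}(E)}E$ using the $\mathbb E_{2q}$-maps $\operatorname{ev}_x$ and $f_y$. This is an $\mathbb E_{2q-1}$-algebra, and in it $x=\operatorname{ev}_x(z)=f_y(z)=0$.

The two maps induce the same character of the polynomial ring $\mathbb T/\mathfrak m$. So the $E^2$-page of the Künneth spectral sequence for $K_*R$ is an exterior algebra on classes of filtration $1$. The spectral sequence is multiplicative, hence collapses, and $R\ne0$.

Now tensor together these algebras for a finite set of generators of $J_q$. The result is nonzero by the Künneth isomorphism. ∎

## 4. Counting characters

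In this section we prove that $\mathfrak a_q=J_q$. The field $k$ is finite throughout.

Let $E[t]\in\mathcal A$ be the monoid algebra of $\mathbb N$, with $t$ in weight $1$. We put
$$O=\Sigma E[t]=E\oplus\Sigma E(1),\qquad\Gamma=\Sigma^2E[t],\qquad U_i=G_{i+1}E[t]\quad(i\ge1).$$
By Lemma 2.5(3), $U_i$ is the group of characters of $K_*\operatorname{Free}_i(\Sigma^{-i-1}E)$. The map $\operatorname{Sym}(E(1))\to E[t]$ induces on $G_{2q}$ the restriction map
$$\rho_q\colon E_0\to U_{2q-1},$$
whose kernel is $\mathfrak a_q$. In particular $\rho_1$ is the surjection $E_0\to U_1=k$.

We need one direct calculation, for which we follow Yamaguchi [Yam88].

**Lemma 4.1.** *The group $U_2$ is zero.*

*Proof.* We must show that $K(h)_*\Omega^2S^3$, graded by the Snaith splitting and with scalars extended to $k$, has no nontrivial character.

The homology of $\Omega^2S^3$ has primitive generators $x_j$ for $j\ge0$ and $y_j$ for $j\ge1$. They have weight $p^j$ and degrees $2p^j-1$ and $2p^j-2$. At odd primes they generate freely. At $p=2$ the homology is polynomial on the $x_j$, and $y_j=x_{j-1}^2$.

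The first Atiyah–Hirzebruch differential is given by the Milnor operation $Q_h$. It sends $x_j$ to a unit multiple of $y_{j-h}^{p^h}$ for $j>h$, and kills the other generators. The next page is generated by $x_0,\dots,x_h$ and the $y_j$, all of which are now nilpotent. A later differential must carry a generator to a primitive of the same weight, lower degree and opposite parity. The only candidates are $x_j\mapsto y_{j-a}^{p^a}$ with $a<h$, and these are too short. So the spectral sequence collapses here.

Lift the generators to Morava $K$-theory. For a generator $g$ of weight $w$ and degree $d$, put $\delta(g)=2-d/w$. These numbers are positive and tend to zero. If $\chi$ is a nontrivial character, we may therefore choose $g$ with $\chi(g)\ne0$ and $\delta(g)$ maximal. Some power $g^N$ is a combination of monomials of weight $Nw$ and degree less than $Nd$. Each such monomial has a factor with larger $\delta$. Hence $\chi(g)^N=0$, a contradiction. ∎

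**Lemma 4.2.** *The algebras $E[t]$, $O$ and $\Gamma$ are finite, and every $U_i$ is a finite group.*

*Proof.* Write $O=E\oplus Z(1)$ with $Z=\Sigma^{-1}E$. Then
$$L_wO=(B_w\otimes Z^{\otimes w})_{h\Sigma_w},$$
where $B_w$ is the $w$th term of the bar construction of the commutative operad. The finite complex $B_w$ is dual to the $w$th Goodwillie derivative of the identity [Chi05]. By Tate vanishing, $L_wO$ is dual to the completed $E$-homology of the $w$th Goodwillie layer of $S^1$.

Arone and Mahowald show that this layer is $p$-locally trivial unless $w=p^j$, and is $K(h)$-acyclic if $j>h$ [AM99]. So $O$ is finite. Indecomposables commute with suspension, so $E[t]$ and $\Gamma$ are finite too.

Fix $i\ge2$, so that $U_i=G_iO$. For $a\in E_0$, let $[a]$ be the endomorphism of $O$ which is multiplication by $a$ in weight $1$. Let $T_j$ be the operator induced by $[u_j]$. These operators commute.

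We claim that each $T_j$ is nilpotent on $U_i$. Put $a=u_j^{2(i+1)}$. By [Bur22, Theorem 1.4], applied to the square $u_j^2$, the module $R=E/a$ is an $\mathbb E_i$-algebra. The $\mathbb E_i$-map
$$F_iO\xrightarrow{[a]}F_iO\to R\otimes F_iO$$
is null on the free generator, so it factors through the augmentation. Its second arrow is injective on $K_*$. Hence $[a]$ is zero on $K_*F_iO$ in positive weights, which proves the claim.

By Construction 2.6 and Proposition 2.7, $U_i$ has a finite filtration whose quotients are subquotients of the groups $M_w=\pi_0\Sigma^iL_wO$. The subgroups involved are closed and stable under the $T_j$. Each $M_w$ is a finitely generated $E^0B\Sigma_w$-module, on which $T_j$ acts as $P_w(u_j)$.

We next show that the ring
$$E^0B\Sigma_w\big/\big(P_w(u_0),\dots,P_w(u_{h-1})\big)$$
is finite. By character theory, $E^0B\Sigma_w$ embeds into a finite product of rings, each finite over $E_0$ and classifying a tuple of subgroups $A_l\subset\mathbb G$. So every prime $\mathfrak p$ of $E^0B\Sigma_w$ is pulled back from one of these rings, where $P_w(u_j)$ becomes $\prod_lu_j(\mathbb G/A_l)$. If $\mathbb G$ has height $j<h$ at $\mathfrak p$, then so does each $\mathbb G/A_l$, and hence $P_w(u_j)\notin\mathfrak p$. The displayed quotient is therefore supported over $\mathfrak m$, and so it is finite.

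It follows that $M_w$ is finitely generated over $\mathbb Z_p[[T_0,\dots,T_{h-1}]]$, and that its support meets the locus $T_0=\dots=T_{h-1}=0$ only at the closed point. A subquotient on which every $T_j$ is nilpotent is thus finite. ∎

The next construction is a graded analogue of the James and Toda fibrations. Our way of comparing the two sequences is modelled on Gray's degree $p$ map $\Omega^2S^{2np+1}\to S^{2np-1}$ (see [Ric14]).

**Construction 4.3.** Write $A\langle p\rangle$ for $A$ with its weights multiplied by $p$. This does not change $G_iA$.

The ring $\pi_0\Gamma$ is a divided power algebra with basis $\gamma_j$. The maps from $\operatorname{Sym}(E(1))$ to $E[t]$ and to $\Gamma$ are equivalences in weights below $p$. So all three algebras have the same truncation $C$ to weights below $p$. We claim that there are cofiber sequences
$$E[t]\langle p\rangle\to E[t]\to C,\qquad\qquad\Gamma\langle p\rangle\xrightarrow{\ \mathsf H\ }\Gamma\to C.$$
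The first is given by $t\mapsto t^p$.

For the second, note that pushouts in $\mathcal A^{\mathrm{op}}$ are universal, because base change of modules is exact. So the James splitting holds in $\mathcal A^{\mathrm{op}}$ [DH19], and $\Sigma X^{\wedge p}$ is a retract of $\Sigma\Omega\Sigma X$ there. Taking $X=E\oplus E(1)$ and returning to $\mathcal A$, we find that $O\langle p\rangle$ is a retract of $\Omega\Gamma$.

Let $\mathsf H$ be adjoint to the inclusion of this retract. It is an equivalence in weight $p$. Since $(pj)!/((p!)^jj!)$ is prime to $p$, it sends each $\gamma_j$ to a unit multiple of $\gamma_{pj}$. So $\pi_0\Gamma$ is free over $\pi_0\Gamma\langle p\rangle$ on $\gamma_0,\dots,\gamma_{p-1}$, and the cofiber of $\mathsf H$ is $C$. ◁

The map $E[t]\langle p\rangle\to E[t]$ becomes null after one suspension, since $O$ lies in weights at most $1$. For $i\ge2$ we therefore have exact sequences
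$$0\to U_{i-1}\xrightarrow{\alpha}G_iC\xrightarrow{\partial'}U_i\to0,\tag{4.1}$$
$$U_{i+1}\xrightarrow{\mathsf H}U_{i+1}\xrightarrow{\beta}G_iC\xrightarrow{\partial}U_{i+2}\xrightarrow{\mathsf H}U_{i+2}.\tag{4.2}$$
For $i=2q$ the construction of $C$ gives
$$\beta\rho_{q+1}=\alpha\rho_q.\tag{4.3}$$

If a character vanishes in positive weights below $w$, then its image under $\mathsf H$ vanishes in positive weights below $pw$. As $U_i$ is finite, $\mathsf H$ *is nilpotent on* $U_i$.

**Proposition 4.4.** *The group $U_i$ is zero for all even $i$.*

*Proof.* For $i\ge3$, let $c_i$ be the common order of the kernel and cokernel of $\mathsf H$ on $U_i$. Computing the order of $G_iC$ from (4.1) and from (4.2) gives
$$c_{i+1}\,c_{i+2}=|U_{i-1}|\,|U_i|\qquad(i\ge2).$$
By Lemma 4.1, the map $\alpha\colon U_1\to G_2C$ is an isomorphism. Since $\rho_1$ is onto, (4.3) shows that $\beta\colon U_3\to G_2C$ is onto. Thus $c_3=|U_1|$, and by induction $c_{i+2}=|U_i|$ for all $i\ge1$.

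If $U_i=0$, then $\mathsf H$ is both bijective and nilpotent on $U_{i+2}$, so $U_{i+2}=0$. Lemma 4.1 starts the induction. ∎

**Proposition 4.5.** *The map $\rho_q$ is surjective, and its kernel $\mathfrak a_q$ is $J_q$.*

*Proof.* The map $D\to\Gamma_p$ is dual to the weight $p$ part of $\operatorname{Free}_1(E)\to\operatorname{Sym}(E)$, which is the split inclusion of a point in $B\Sigma_p$. So $\pi_0D\to\pi_0\Gamma_p$ is onto. The composite $\operatorname{Sym}(E(p))\to\Gamma\langle p\rangle\to\Gamma$ therefore factors through $\theta$. Applying $G_{2q}$ and Proposition 3.3, we obtain
$$\mathsf H\rho_{q+1}(E_0)\subseteq\rho_{q+1}(J_q).\tag{4.4}$$

By Proposition 4.4, the map $\alpha\colon U_{2q-1}\to G_{2q}C$ is an isomorphism. Suppose that $\rho_q$ is onto. Then (4.2) and (4.3) give
$$U_{2q+1}=\rho_{q+1}(E_0)+\mathsf HU_{2q+1}.$$
The operator $\mathsf H$ is nilpotent, and it preserves $\rho_{q+1}(E_0)$ by (4.4). So $\rho_{q+1}$ is onto, and surjectivity follows by induction.

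The composite of $\theta$ with the map to $C$ is null for reasons of weight. Since $\alpha$ is injective, this gives $J_q\subseteq\mathfrak a_q$.

Conversely, let $x\in\mathfrak a_q$. By (4.2) and (4.3), the element $\rho_{q+1}(x)$ lies in the image of $\mathsf H$. By surjectivity and (4.4), it lies in $\rho_{q+1}(J_q)$. Thus $\mathfrak a_q=J_q+\mathfrak a_{q+1}$, and so $\mathfrak a_q=J_q+\mathfrak a_r$ for all $r\ge q$.

The ideals $\mathfrak a_r$ have zero intersection, so by Chevalley's lemma they tend to zero $\mathfrak m$-adically. As $J_q$ is closed, $\mathfrak a_q=J_q$. ∎

The odd-indexed cases of the same two sequences tell us which powers of $p$ lie in $J_q$.

**Proposition 4.6.** *For $x\in E_0$, we have $px\in J_{q+1}$ if and only if $x\in J_q$. In particular $J_q\cap\mathbb Z_p=(p^q)$.*

*Proof.* For $q=1$ this follows from Lemma 3.1, since $J_1=\mathfrak m$ and $pJ_1\subseteq J_2\subseteq\mathfrak m^2$.

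Let $q\ge2$. By Proposition 4.4, both boundary maps
$$\partial'\colon G_{2q-1}C\to U_{2q-1},\qquad\partial\colon G_{2q-1}C\to U_{2q+1}$$
are injective. We compare them in weight $p$. Suspending the sequences of Construction 4.3 gives cofiber sequences of modules
$$O_p\to(\Sigma C)_p\to(\Sigma^2E[t]\langle p\rangle)_p=\Sigma^2E,$$
$$(\Sigma\Gamma)_p\to(\Sigma C)_p\to(\Sigma^2\Gamma\langle p\rangle)_p=\Sigma^2E.$$

Since $O_p=0$, the first identifies $(\Sigma C)_p$ with $\Sigma^2E$. Through weight $p$, the ring $\pi_0\Gamma$ is $E_0[\gamma_1,\gamma_p]/(\gamma_1^p-p!\,\gamma_p)$. Computing Tor gives $(\Sigma\Gamma)_p\simeq\Sigma E/p$. So the last map of the second sequence is $\epsilon p$ for a unit $\epsilon\in E_0$.

Apply $G_{2q-2}$ to the map $\operatorname{Sym}(\Sigma^2E(p))\to\Sigma C$ which is the identity in weight $p$. We obtain $\sigma\colon E_0\to G_{2q-1}C$ with
$$\partial'\sigma(x)=\rho_q(x),\qquad\partial\sigma(x)=\rho_{q+1}(\epsilon px).$$
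Thus each of the conditions $x\in\mathfrak a_q$ and $px\in\mathfrak a_{q+1}$ is equivalent to $\sigma(x)=0$. ∎

## 5. Nonzero $\mathbb E_n$-quotients

We first remove the restriction on the residue field.

**Lemma 5.1.** *We have $\mathfrak a_q=J_q$ over every perfect field $k$.*

*Proof.* The ideal $J_q$ is extended from $\mathbb F_p$. By Proposition 4.5 over $\mathbb F_p$, there is an $N$ such that both $J_q$ and $\mathfrak a_q$ contain $\mathfrak m^N$ for every $k$. Teichmüller expansions in the monomials of degree less than $N$ give representatives for $E_0(k)/\mathfrak m^N$. They are parametrized by the $k$-points of a finite-dimensional affine space over $\mathbb F_p$.

Let $B$ be the perfection of its coordinate ring, and let $x\in E_0(B)$ be the universal expansion. Membership in $\mathfrak a_q$ is cut out by the positive weight values of the $B$-valued character $\chi_x$. Membership in $J_q$ is cut out by the coordinates of $x$ in $E_0(B)/J_q$, which is a finite sum of truncated Witt vector groups of $B$. These two closed subsets have the same points over every finite field, so they coincide. ∎

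*Proof of Theorem 1.3.* Put $q=\lfloor n/2\rfloor+1$, so that $2q-2\le n\le2q-1$. The ideal $J_q$ can be killed by Corollary 3.4. Conversely, an element which can be killed lies in $\mathfrak a_q$. For $q\ge2$ this is Lemma 2.3, and for $q=1$ it says that a unit cannot be killed. Now apply Lemma 5.1. ∎

*Proof of Theorem 1.4.* The second condition implies the first by Theorem 1.3.

Conversely, let $R$ be as in the first condition. By [BSY22, §§4–5], there is a perfect algebra $B$ of Krull dimension zero and a nilpotence detecting map $L_{T(h)}A\to E(B)$. Base change along such a map carries nonzero algebras to nonzero algebras. So $K(h)_*(R\otimes_AE(B))$ is a nonzero $B$-module, and it remains nonzero after localizing at some maximal ideal.

This localization of $B$ is a field $k$ obtained by inverting idempotents. Hence $K(h)_*(R\otimes_AE(k))\ne0$, and the same holds after replacing $k$ by its algebraic closure. Theorem 1.3 now shows that the image of $I$ lies in $J_{\lfloor n/2\rfloor+1}$. ∎

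The other statements of the introduction follow by taking $k=\mathbb F_p$.

*Proof of Theorem 1.1.* If $R$ is an $\mathbb E_n$-ring with $K(h)_*R\ne0$, then $L_{K(h)}(E\otimes R)$ is a nonzero $\mathbb E_n$-$E$-algebra. So by Theorem 1.3, a ring as in the statement exists exactly when $p^q\in J_{\lfloor n/2\rfloor+1}$. By Proposition 4.6 this means $q\ge\lfloor n/2\rfloor+1$, that is, $n\le2q-1$. ∎

*Proof of Corollary 1.2.* The localization $R[x^{-1}]$ is an $\mathbb E_{2q}$-ring [MNN15] in which $p^q=0$. It is rationally trivial, it is $\mathbb F_p$-acyclic by hypothesis, and it is $K(h)$-acyclic for $1\le h<\infty$ by Theorem 1.1. So it is zero by the nilpotence theorem [HS98].

For the last claim, take $x=1$ in a nonzero $K(1)$-local $\mathbb E_{2q-1}$-$E$-algebra with $p^q=0$. ∎

*Proof of Corollary 1.5.* For $h=j$ the first claim is immediate. For $h>j$, the image of $v_j^a$ in $E_0$ has $\mathfrak m$-adic order $a<cq$. By Lemma 3.1 it does not lie in $J_q$, so $L_{K(h)}(E\otimes R)=0$ by Theorem 1.3.

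A generalized Moore spectrum of type $h$ is not $K(h)$-acyclic. The second claim therefore follows from the first and from Theorem 1.1. ∎

## Appendix A. Exactness for characters

We prove Proposition 2.7. Exactness arguments of this kind for fibrations of $H$-spaces go back to Moore and Smith, and to Bousfield in Morava $K$-theory [Bou96]. Here we can pass freely between an algebra and its dual, which lets us use only spectral sequences that collapse.

Throughout, $k$ is finite. A *bialgebra* is weight-graded, connected, of finite type, and bicommutative for the symmetry of Convention 5. We write $\operatorname{Ch}(H)$ for the group of characters of $H$. We write $\operatorname{Gr}(H)=\operatorname{Ch}(H^\vee)$ for the group of grouplike elements in the weight completion of $H$. Thus
$$G_iA=\operatorname{Ch}(K_*F_iA)=\operatorname{Gr}(K_*\Sigma^iA).$$

**Lemma A.1.** *Let $H'\subseteq H$ be bialgebras, and put $H''=k\otimes_{H'}H$. Then $H$ is free over $H'$, and the following sequences are exact:*
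$$0\to\operatorname{Ch}H''\to\operatorname{Ch}H\to\operatorname{Ch}H'\to0,$$
$$0\to\operatorname{Gr}H'\to\operatorname{Gr}H\to\operatorname{Gr}H''\to0.$$

*Proof.* The coaction $H\to H\otimes H''$ is $H'$-linear. This holds at $p=2$ as well, because $QH'$ maps to zero in $H''$. The argument of [MM65, §4] then gives $H\cong H'\otimes H''$ as modules and comodules. So $H$ is free, and $H'$ is the subspace of coinvariants. This proves exactness of both sequences except on the right. By duality, it remains to show that characters extend from $H'$ to $H$.

Consider the ideal generated by the odd elements if $p$ is odd, and by the image of $Q$ if $p=2$. It is nil and has commutative quotient. Dividing by all nilpotents therefore gives an inclusion of ordinary reduced commutative Hopf algebras, with the same characters as before.

Pass to the sub-Hopf algebras generated in weights at most $w$. Their spectra give a surjection of algebraic groups. The kernel is connected, because its coordinate ring is connected graded. By Lang's theorem, the map is onto on $k$-points. The extensions of a given character to these subalgebras thus form an inverse system of finite nonempty sets, which has a nonempty limit. ∎

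**Lemma A.2.** *Let $S=\operatorname{Sym}(Y(w))$ with $Y$ free of rank one, and let $S\to B\to C$ be a cofiber sequence in $\mathcal A$. For $i\ge2$, the sequence*
$$G_iS\to G_iB\to G_iC\to G_i\Sigma S$$
*is exact. If $\Sigma^iY$ is even, then $G_iB\to G_iC$ is onto.*

*Proof.* Let $T\to X\to X'$ denote the sequence

- $\Sigma^iS\to\Sigma^iB\to\Sigma^iC$, if $\Sigma^iY$ is even;
- $F_i\Sigma S\to F_iC\to F_iB$, if $\Sigma^iY$ is odd.

By Lemma 2.5, in both cases $T\simeq\operatorname{Sym}(E(w))$ and $X'\simeq X\otimes_TE$. Since $i\ge2$, the bar filtration of $X'$ respects the product and the coproduct.

The bialgebra $K_*T$ is even and polynomial. Let $\overline T$ be its image in $K_*X$, which is central, and let $N$ be its Hopf kernel. The algebra $N$ is reduced, hence polynomial by Borel's theorem. Put $H=k\otimes_{\overline T}K_*X$. Freeness and change of rings give
$$\operatorname{Tor}^{K_*T}(K_*X,k)\cong H\otimes\operatorname{Tor}^N(k,k).$$
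The second factor is exterior on odd classes of filtration $1$, so the bar spectral sequence collapses. In particular $H\to K_*X'$ is injective.

Give $\Lambda=k\otimes_HK_*X'$ the image filtration. Its filtration $0$ part is $k$, its filtration $1$ part is $k\oplus W$ with $W$ odd, and it is generated by $W$. Since the coproduct respects the filtration, $W$ consists of primitives.

For $a\in W$, the class $a^2$ is even and has filtration at most $1$, so it vanishes. At $p=2$ the same applies to $Qa$. Thus $\Lambda$ is a quotient of an exterior Hopf algebra on primitives, and $\operatorname{Ch}\Lambda=\operatorname{Gr}\Lambda=0$.

Now apply Lemma A.1, and its dual for the first arrow, along the chain
$$K_*T\twoheadrightarrow\overline T\hookrightarrow K_*X\twoheadrightarrow H\hookrightarrow K_*X'\twoheadrightarrow\Lambda .$$
In the even case, taking $\operatorname{Gr}$ shows that $G_iS\to G_iB\to G_iC\to0$ is exact. In the odd case, taking $\operatorname{Ch}$ shows that $0\to G_iB\to G_iC\to G_i\Sigma S$ is exact. Consecutive maps in the statement compose to zero, so this proves the lemma. ∎

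*Proof of Proposition 2.7.* It is enough to prove that $G_iA\to G_iB\to G_iC$ is exact whenever $A$ is finite. Since $E_0$ is regular and local, every perfect module is built from finitely many free modules of rank one. So $A$ is built from finitely many cells of rank one, and we induct on their number.

Let $S\to A$ be the first cell, and write $A/S$ and $B/S$ for the cofibers. Suppose that $b\in G_iB$ maps to zero in $G_iC$. By induction, its image in $G_i(B/S)$ comes from some $\bar a\in G_i(A/S)$. The image of $\bar a$ in $G_i\Sigma S$ equals that of $b$, which is zero. By Lemma A.2, $\bar a$ lifts to some $a\in G_iA$. By the same lemma, the difference between $b$ and the image of $a$ comes from $G_iS$. Hence $b$ comes from $G_iA$.

It remains to treat (2.1). It is bijective for $\Sigma^iY=E$ by Recollection 2.1. For $\Sigma^iY=\Sigma E$ both sides vanish, by the last claim of Lemma A.2 with $B=E$. The general case follows from the five lemma, since periodicity lets us take $i$ large.

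Finally, each $P_r(u_j)$ with $r\ge1$ is nilpotent in $E^0B\Sigma_r/\mathfrak m$. So $x\mapsto\chi_x$ is continuous. Choosing generators of $\pi_0\Sigma^iY$ shows that (2.1) is continuous, and hence a homeomorphism. ∎
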